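\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\Exc}{\mathscr E}
\newcommand{\Trop}{\mathrm{Trop}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\mm}{\mathfrak m}

\title{Convergence of pull-backs of arbitrary currents for endomorphisms of $\mathbb P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every holomorphic endomorphism of $\PP^k$ of degree at least two has an iterate under which the normalized pull-backs of every positive closed current, of any bidegree, converge. No genericity is assumed. We compute the limit from the tropicalization of the current in coordinates attached to the map. This also describes all totally invariant currents.
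\end{abstract}

\section{Introduction}
Fix a holomorphic endomorphism $f$ of $\PP^k$ of algebraic degree $d\geq2$ and a lift $F=(F_0,\ldots,F_k)$ to $\C^{k+1}.$ The Green function is $G=\lim d^{-n}\log\|F^n\|$ and the Green current is $T=dd^cG.$ On positive closed $(p,p)$-currents, the operator $L=d^{-p}f^*$ is continuous and preserves the mass \cite{ds-pull}, and $L^n\omega^p$ tends to $T^p$ for the Fubini-Study form $\omega.$ Dinh and Sibony conjectured that $L^n[V]$ tends to $\deg(V)T^p$ for a generic analytic set $V$ of codimension $p,$ see \cite{ds-equi,taflin}. Genericity is needed because $L$ may have an infinite-dimensional family of fixed points. This raises the question of what happens to an arbitrary analytic set or current. We show that the only obstruction to convergence is a finite period, as for $z\mapsto z^{-d}.$

\begin{theorem}\label{th main}
For every $f$ as above there is an integer $N\geq1$ such that, for every $1\leq p\leq k$ and every positive closed $(p,p)$-current $S$ on $\PP^k,$ the sequence $L^{Nn}S$ converges as $n\to\infty.$
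\end{theorem}

We need some notation to describe the limit. A \textit{potential} is a plurisubharmonic (psh) function $U$ on $\C^{k+1}$ with $U(\lambda x)=U(x)+\log|\lambda|.$ Its directional Lelong numbers are recorded by the convex function
$$h_U(a)=\lim_{t\to+\infty}t^{-1}\sup\{U(x)\,:\,|x_i|\leq e^{ta_i}\text{ for all }i\},\qquad a\in\R^{k+1}.$$
For a family $(U_0,\ldots,U_k)$ of potentials, put $U_i^M=\max(U_i,\max_jU_j-M).$ Let $\pi_1[x:y]=[x]$ and $\pi_2[x:y]=[y]$ be the two projections to $\PP^k$ of the blow-up of $\PP^{2k+1}$ along $\{x=0\}\cup\{y=0\}.$ Finally, let $L_0$ be the operator $L$ of the power map $[x_0^d:\cdots:x_k^d],$ and let $\overline S$ be the average of $S$ under the diagonal unitary matrices. We will see that
$$\Trop(S):=\lim_{n\to\infty} L_0^n\overline S$$
always exists. For the closure of a subvariety of $(\C^*)^k,$ it is the current associated with its tropical variety \cite{babaee}. We write $\Exc$ for the exceptional set, that is, the largest proper analytic subset with $f^{-1}(\Exc)=\Exc.$

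\begin{theorem}\label{th limit}
After replacing $f$ by an iterate and making a linear change of coordinates, the following holds. Each sequence $d^{-n}\log|(F^n)_i|$ converges in $L^1_{loc}$ to a potential $G_i.$ It differs by a bounded function from a maximum $\Psi_i$ of finitely many convex combinations of the $\log|x_j|.$ Moreover:
\begin{enumerate}
\item For every potential $U,$ we have $L^n(dd^cU)\to dd^ch_U(G_0,\ldots,G_k).$
\item For every positive closed $(p,p)$-current $S$ with no mass on $\Exc,$
$$\lim_{n\to\infty}L^nS=\lim_{M\to\infty}(\pi_1)_*\Big(\pi_2^*\Trop(S)\wedge\bigwedge_{i=0}^kdd^c\max\big(G_i^M(x),\Psi_i^M(y)\big)\Big).$$
\item If no iterate of $F$ has the form $(F'(x'),F''(x',x''))$ for a non-trivial linear splitting $x=(x',x''),$ then the limit in (2) is $\|S\|T^p.$
\end{enumerate}
\end{theorem}

The components of $\Exc$ are linear subspaces (Section \ref{sec exc}), so the part of $S$ carried by $\Exc$ is described by the same theorem in lower dimension. For a hypersurface with equation $\sum c_\alpha x^\alpha=0,$ the limit is
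$$dd^c\max_{c_\alpha\neq0}(\alpha_0G_0+\cdots+\alpha_kG_k).$$
A totally invariant current is its own limit, so the theorem describes all such currents. For instance, the totally invariant $(1,1)$-currents of mass $1$ of the iterate are exactly the currents $dd^c\max_{\alpha\in\Delta}\sum\alpha_iG_i,$ where $\Delta$ is a non-empty compact convex subset of the standard simplex. The generic behavior is the special case $\Trop(S)=\Trop(\omega^p)$ of (2). We give no speed of convergence.

In dimension $1,$ Theorem \ref{th main} follows from the work of Brolin \cite{brolin}, Lyubich \cite{lyubich} and Freire-Lopes-Ma\~n\'e \cite{flm}. The case $p=k$ is covered by results of Forn\ae ss-Sibony, Briend-Duval and Dinh-Sibony, see \cite[Section 1.4]{ds-lec}. For $p<k,$ earlier work mostly gives conditions for the limit to be $T^p.$ For $p=1,$ Favre and Jonsson found the exact condition in dimension $2$ \cite{fj-brolin,fj-eigen}. Sufficient conditions in any dimension are in \cite{fs,guedj,ds-equi,parra}, and Taflin obtained an exponential speed \cite{taflin}. In the other bidegrees, Dinh and Sibony treated generic maps \cite{ds-super}, and Ahn treated currents which are smooth near an invariant analytic set \cite{ahn}. The closest result without genericity is that of Babaee \cite{babaee}, for subvarieties and the power map.

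The proof has two parts. In the first, we encode the contraction of $f^n$ at the scale $e^{-d^n}$ by orbits of valuations, in the spirit of \cite{fj-eigen}, and we show that these valuations are all monomial in one system of coordinates (Section \ref{sec val}). The key point is that a non-trivial orbit forces an invariant linear fibration. Volume estimates as in \cite{fs,guedj,taflin} then settle the case $p=1$ (Section \ref{sec psh}). In the second part, we show by induction on the dimension of the current that every limit value of $L^nS$ is reproduced by an explicit kernel, which only sees $\Trop(S)$ (Sections \ref{sec ker} and \ref{sec conv}).

Here are our conventions. Positivity of currents is meant in the strong sense, and positivity of test forms in the dual sense. A $(p,p)$-current $S$ has dimension $q=k-p$ and mass $\|S\|=\langle S,\omega^q\rangle.$ We use the maximum norm on $\C^{k+1}$ and $\R^{k+1}.$ For $b\in\R^{k+1},$ $e^b$ is the diagonal matrix with entries $e^{b_i}.$ The Jacobian determinant of $F^n$ is $J_n,$ and $J=J_1.$ For a homogeneous polynomial $P=\sum c_\alpha x^\alpha\neq0,$ we put $h_P(a)=\max_{c_\alpha\neq0}\langle\alpha,a\rangle.$ We refer to \cite{demailly} for pluripotential theory. By the CLN inequality we mean the following form of the Chern-Levine-Nirenberg inequality. If $dd^c\psi\geq-c\omega$ and the $U_j$ are continuous potentials, then $\int\psi\,S\wedge dd^cU_1\wedge\cdots\wedge dd^cU_q$ changes by $O(c\|S\|\|U_1-U_1'\|_\infty)$ when $U_1$ is replaced by $U_1'.$ Applied to $\max(\psi/t,-1)$ with $t\to\infty,$ it shows that $S\wedge T^q$ and $S\wedge\omega^q$ give the same mass to each analytic set.

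\section{Partial Green functions}\label{sec green}
The constructions of this section are valid in any coordinates. Consider the polyhedral cone
$$\Sigma=\{b\in\R^{k+1}\,:\,h_{F_i}(b)\leq db_i\text{ for }0\leq i\leq k\}.$$
It is stable under addition of constant vectors and under coordinatewise minimum.

\begin{lemma}\label{le cone}
For $b\in\Sigma$ we have $h_J(b)=(d-1)\sum b_i$ and, uniformly in $b$ and $x\neq0,$
$$\log\|e^{-db}F(x)\|=d\log\|e^{-b}x\|+O(1).$$
\end{lemma}
\begin{proof}
The maps $e^{-db}\circ F\circ e^b$ have bounded coefficients and the same resultant as $F.$ So they lie in a compact family of non-degenerate homogeneous maps, which gives the estimate. The norms of their Jacobians are bounded above and below. Hence $h_J(b)-(d-1)\sum b_i$ is bounded on $\Sigma,$ and it vanishes by homogeneity.
\end{proof}

For $a\in\R^{k+1},$ let $r(a)$ be the smallest $b\in\Sigma$ with $b\geq a.$ By linear programming duality, each $r_i$ is a maximum of finitely many convex combinations of the $a_j.$ Define the potentials
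$$\Psi_i(x)=r_i(\log|x_0|,\ldots,\log|x_k|)=\inf_{b\in\Sigma}\big(b_i+\log\|e^{-b}x\|\big).$$
Lemma \ref{le cone} gives $\Psi_i\circ F=d\Psi_i+O(1).$ Hence $G_i:=\lim d^{-n}\Psi_i\circ F^n$ is a potential, $e^{G_i}$ is continuous, and
\begin{equation}\label{eq Gi}
G_i=\Psi_i+O(1),\qquad G_i\circ F=dG_i,\qquad \log|(F^n)_i|\leq d^nG_i+O(1).
\end{equation}
Put $\Phi=(G_0,\ldots,G_k).$ The set $Z_\infty$ where some $G_i$ equals $-\infty$ is a union of coordinate subspaces, and $\Phi$ takes values in $\Sigma$ outside $Z_\infty.$ For $b\in\Sigma$ we have $\max_i(\Psi_i-b_i)=\log\|e^{-b}x\|.$ Therefore, uniformly in $b\in\Sigma,$
\begin{equation}\label{eq Gb}
G^{(b)}:=\max_i(G_i-b_i)=\log\|e^{-b}x\|+O(1).
\end{equation}
In particular $\max_iG_i=G.$

\section{Bounded orbits of valuations}\label{sec val}
Let $R=\C[x_0,\ldots,x_k]=\bigoplus R_m.$ We consider real valuations $v$ on $R,$ trivial on $\C,$ such that $\min_iv(x_i)=0$ and the value of a polynomial is the least value of its homogeneous components. From now on, polynomials are homogeneous. The \textit{monomial valuation} with weights $w$ is $v_w(P)=-h_P(-w).$ The map $F$ acts by
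$$F_\bullet v(P)=d^{-1}v(P\circ F).$$
Let $\mathscr V_C$ be the set of valuations such that $v(\partial_iP)\geq v(P)-C$ for all $i$ and $P.$ They satisfy $0\leq v(P)\leq C\deg P$ for $P\neq0,$ so $\mathscr V_C$ is compact for pointwise convergence. A \textit{bounded orbit} is a sequence $\mathbf v=(v_n)_{n\in\mathbb Z}$ in some $\mathscr V_C$ with $v_{n+1}=F_\bullet v_n.$ This section proves the following result.

\begin{theorem}\label{th val}
After replacing $F$ by an iterate and making a linear change of coordinates, every bounded orbit is constant and equal to some $v_w$ with $-w\in\Sigma.$
\end{theorem}

The distance to monomial valuations is controlled by
$$\beta(\mathbf v)=\sum_{j\geq1}d^{-j}v_{-j}(J)-\sum_iv_0(x_i),$$
which is a continuous function on the space of orbits in $\mathscr V_C.$

\begin{lemma}\label{le beta}
Let $\mathbf v$ be a bounded orbit and $w_i=v_0(x_i).$ Then $\beta(\mathbf v)\geq0$ and
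$$v_w(P)\leq v_0(P)\leq v_w(P)+(k+1)\beta(\mathbf v)\deg P.$$
\end{lemma}
\begin{proof}
By the chain rule,
\begin{equation}\label{eq chain}
(\partial_iP\circ F^n)\,J_n=\Jac\big((F^n)_0,\ldots,P\circ F^n,\ldots,(F^n)_k\big),
\end{equation}
with $P\circ F^n$ in position $i.$ Apply $d^{-n}v_{-n}$ and let $n\to\infty.$ This gives $v_0(x_i\partial_iP)\geq v_0(P)-\beta(\mathbf v),$ and the case $P=x_i$ shows that $\beta(\mathbf v)\geq0.$ Each monomial of $P$ can be isolated by applying at most $(k+1)\deg P$ operators $x_i\partial_i-c.$ The upper bound follows, and the lower bound is clear.
\end{proof}

We use two classical invariants, see \cite[Sections 2 and 3]{bj}. The first is $\tau(v)=\sup v(P)/\deg P.$ When it is finite, the mean of the jumping numbers of $v$ on $R_m,$ divided by $m,$ has a limit $\theta(v).$ Clearly $\tau(F_\bullet v)\leq\tau(v).$ Recall that $R$ is a free module over $F^*R.$ Let $\tr(P)(y)$ be the mean of $P$ on $F^{-1}(y),$ counted with multiplicity.

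\begin{lemma}\label{le theta}
Let $v,v'$ be valuations with finite $\tau.$
\begin{enumerate}
\item If $v'\leq v$ and $\theta(v)\leq\theta(v'),$ then $v'=v.$
\item We have $\theta(F_\bullet v)\leq\theta(v).$ In case of equality, $F_\bullet v(\tr P)\geq v(P)/d$ for all $P.$
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $v'(P)<v(P)$ for some $P.$ Let $\chi\leq\min(v,v')$ be a function defining a filtration on each $R_m.$ Fix a small $\epsilon>0,$ let $s$ be large and put $t=\lfloor\epsilon s\rfloor,$ $m=s\deg P+t.$ On the subspace $P^sR_t$ we have $\chi\leq v-cm,$ and this subspace has dimension at least $c\dim R_m,$ with $c>0$ independent of $s.$ Sums of jumping numbers are additive in exact sequences, so $\theta(\chi)<\theta(v)$ whenever $\theta(\chi)$ exists. Taking $\chi=v'$ proves (1).

For (2), take a homogeneous basis $(e_i)$ of $R$ over $F^*R$ and put
$$\chi\Big(\sum e_i\cdot P_i\circ F\Big)=\min v(P_i\circ F).$$
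Then $\chi\leq v$ and $\theta(\chi)=\theta(F_\bullet v).$ If the inequality on traces fails for $P,$ then some Galois conjugate of $P$ has value less than $v(P).$ In other words, some extension $v'$ of $v|_{F^*R}$ to $R$ has $v'(P)<v(P).$ All these extensions are non-negative by integrality. Hence $\chi\leq v',$ and $v'(Q)$ is at most the value of the norm of $Q,$ which is $O(\deg Q).$ The first paragraph applies and gives $\theta(\chi)<\theta(v).$
\end{proof}

A bounded orbit is \textit{regular} if $\tau(v_n)$ and $\theta(v_n)$ do not depend on $n.$

\begin{lemma}\label{le regular}
If all regular orbits are constant and monomial, then the conclusion of Theorem \ref{th val} holds.
\end{lemma}
\begin{proof}
Let $\mathbf v$ be a bounded orbit. The limit set of its backward shifts is compact, so it carries a shift-invariant Radon probability measure. The functions $\tau$ and $\theta$ are bounded, Borel and monotone along orbits. Hence almost every element of the limit set is regular. Such an element is a fixed valuation $v_w.$ Then $-w\in\Sigma,$ and $\beta$ vanishes on this orbit by Lemma \ref{le cone}. By Lemma \ref{le beta} and the continuity of $\beta,$ for each $\epsilon>0$ there are arbitrarily large $n$ with $|v_{-n}-v_w|\leq\epsilon\deg.$ This inequality is preserved by $F_\bullet.$ So $v_j=v_w$ for all $j.$
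\end{proof}

We say that $F$ is \textit{fibered} if $DF(x)V\subset V$ for all $x,$ for some subspace $0\neq V\neq\C^{k+1}.$ This means that $F=(F'(x'),F''(x',x''))$ with $V=\{x'=0\}.$ The maps $F'$ and $F''(0,\cdot)$ are then non-degenerate. The next lemma produces a fibration from an invariant distribution; see \cite{fp} for invariant foliations on surfaces.

\begin{lemma}\label{le foliation}
For $n\geq0,$ let $W_n$ be a set of homogeneous rational $1$-forms on $\C^{k+1},$ not all zero, with $F^*W_{n+1}\subset W_n.$ Let $M_n$ be the module of polynomial vector fields annihilated by $W_n.$ If $M_0$ contains a field which is not proportional to the Euler field, then an iterate of $F$ is fibered.
\end{lemma}
\begin{proof}
The module $M_n$ is graded and is the kernel of a polynomial matrix. Since $F^j$ is flat, for $\xi\in M_n$ the vector $DF^j\cdot\xi$ is an $R$-linear combination of vectors $\eta\circ F^j$ with $\eta\in M_{n+j}.$ Take $\xi\in M_0$ homogeneous and not proportional to the Euler field. For large $j,$ the coefficients of $DF^j\cdot\xi$ have degree less than $2d^j.$ So $M_j$ contains a non-zero constant field or a non-scalar linear field.

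We claim that, for large $n,$ there are subspaces $0\neq V_n\neq\C^{k+1}$ with $DF(x)V_n\subset V_{n+1}$ for all $x.$ If some $M_n$ contains a non-zero constant field, take for $V_n$ the constant fields of $M_n.$ The inclusion holds because $DF$ has degree less than $d.$ Otherwise, comparing degrees gives non-scalar matrices $\eta_n,$ $n\geq j,$ with $DF(x)\eta_nx=\eta_{n+1}F(x).$ So $F\circ e^{s\eta_n}=e^{s\eta_{n+1}}\circ F$ for $s\in\C,$ and $\|e^{s\eta_{n+1}}\|$ is comparable to $\|e^{s\eta_n}\|^d.$ Along a suitable sequence of values of $s,$ each $e^{s\eta_n}/\|e^{s\eta_n}\|$ tends to a matrix $\varpi_n\neq0,$ with $\varpi_j$ singular. Then $F\circ\varpi_n=c_n\varpi_{n+1}\circ F$ with $c_n\neq0,$ and we take $V_n=\ker\varpi_n.$

The dimension of $V_n$ is non-decreasing, hence eventually constant. It remains to see that there are only finitely many pairs $(V,V')$ of equal dimension with $DF(x)V\subset V'$ for all $x,$ for then the sequence $V_n$ has a repetition. These pairs form an algebraic set. Write $F=(F'(x'),F''(x',x''))$ in coordinates adapted to $V$ in the source and to $V'$ in the target. A tangent vector at $(V,V')$ is a pair of matrices $(A,B)$ with $DF'(x')A=B\,\partial_{x''}F''(x).$ Setting $x'=0$ gives $B=0,$ and then $A=0.$
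\end{proof}

To find the distribution we use the slope method, as in \cite{bost,cp}. We recall what is needed from \cite[Chapter 4 and Section 7.2]{cm}. Let $K$ be a field of characteristic zero with a weighted family of non-archimedean absolute values satisfying the product formula. Consider finite-dimensional $K$-vector spaces with an ultrametric norm at each place, given by a fixed basis at all but finitely many places. The degree of such a space is minus the weighted sum of the logarithms of the norms of a generator of its determinant. Let $\mu_{\max}$ be the supremum of $\deg W/\dim W$ over the non-zero subspaces $W.$ Then:
\begin{itemize}
\item the degree is additive in exact sequences;
\item $\mu_{\max}$ is attained, and there is a largest subspace which attains it;
\item $\mu_{\max}(E^{\otimes j})\leq j\mu_{\max}(E).$
\end{itemize}

\begin{proposition}\label{pro fibered}
If there is a regular orbit with $\tau:=\tau(v_n)>0,$ then an iterate of $F$ is fibered.
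\end{proposition}
\begin{proof}
Put $\delta_n(P)=\tau\deg P-v_n(P)\geq0.$ We have $\delta_{n-1}(P\circ F)=d\delta_n(P).$ The polynomials with $\delta_n=0$ span a graded algebra $B_n,$ and $F^*B_{n+1}\subset B_n.$ If $v_n(x_i)=0,$ then $x_i$ is transcendental over $B_n,$ because the terms of a homogeneous relation would have distinct values. So if $B_n\neq\C$ for all $n,$ Lemma \ref{le foliation} applies to the differentials of the homogeneous elements of $B_n.$ After a shift, we may therefore assume that $\delta_n(P)>0$ for all $n\geq-1$ and all non-constant $P.$

Let $K=\C(\PP^k).$ For each $n\in\mathbb Z,$ take as places the prime divisors $\{P=0\},$ with weights $\delta_n(P),$ and the absolute value $|\cdot|_n=e^{-v_n},$ with weight $1.$ The product formula holds. Let $\Omega$ be the space of rational $1$-forms. At the prime divisors we give it the norms defined by the cotangent bundle. At $v_n$ we take the largest ultrametric seminorm with $\|da\|_n\leq|a|_n$ for all $a\in K.$ Its dual on derivations is $\sup_a|\xi a|_n/|a|_n.$ The fields $x_i\partial_j$ span the derivations, are regular, and have norm at most $e^C$ at $v_n.$ So $\|\cdot\|_n$ is a norm, and the maximal slope $\mu_n$ of $\Omega$ is at most $C.$

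If $\eta$ generates the determinant of $W\subset\Omega,$ then
$$\deg_nW=\delta_n(\mathrm{div}\,\eta)-\log\|\eta\|_n.$$
We have $\mathrm{div}\,f^*\eta\geq f^*\mathrm{div}\,\eta,$ and $\|f^*\eta\|_{n-1}\leq\|\eta\|_n^d$ by maximality of the norm. Writing $f^*W$ for the span of the pull-backs, we get
\begin{equation}\label{eq slope}
\deg_{n-1}f^*W\geq d\deg_nW,\qquad\deg_{n-1}\Omega\geq d\deg_n\Omega+\delta_{n-1}(J).
\end{equation}
So $d^j\mu_n\leq C$ for all $j,$ and $\mu_n\leq0.$

We show that $\mu_n=0$ for $n\geq0.$ Fix $\epsilon>0.$ The ratio $\delta_n/\deg$ is positive on irreducible polynomials and has infimum zero. So there are coprime $P_1,P_2$ of the same degree $e$ with $\delta_n(P_i)\leq\epsilon e.$ For large $s,$ let $t=\lceil\epsilon se\rceil$ and let $Y$ be a complement of $P_1R_{t-e}$ in $R_t.$ The sum $V=\sum_{i=0}^sP_1^iP_2^{s-i}Y$ is direct, so $\dim V\geq c\,t^k/\epsilon$ with $c>0$ depending only on $k.$ Let $Q_0$ maximize $\delta_n$ on $V.$ Then $\delta_n(Q_0)\leq(1+\tau)t.$

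Give $K\otimes V$ the norms defined by a basis $(Q_l)$ of $V,$ so that it has degree zero. Let $V^j$ be the subspace of those $\sum a_l\otimes Q_l$ such that
$$\sum_l a_l\,\xi_1\cdots\xi_i(Q_l/Q_0)=0$$
for all $i<j$ and all derivations $\xi_1,\ldots,\xi_i.$ It has codimension at most $j^k$ and vanishes for large $j.$ The same expression with $i=j,$ multiplied by $Q_0,$ embeds $V^j/V^{j+1}$ into $\mathcal O(se+t)\otimes\Omega^{\otimes j}.$ This embedding has norm at most $1$ at each place, if we give $Q_0$ the norm $1$ at $v_n.$ The degree of $\mathcal O(se+t)$ is then $\delta_n(Q_0).$ Hence
$$0\leq\sum_j\dim(V^j/V^{j+1})\big((1+\tau)t+j\mu_n\big).$$
The mean value of $j$ in this sum is at least $c't\epsilon^{-1/k},$ with $c'>0$ depending only on $k.$ Letting $\epsilon\to0$ gives $\mu_n=0.$

For $n\geq0,$ let $W_n\neq0$ be the largest subspace of $\Omega$ of degree zero. By \eqref{eq slope}, we have $f^*W_{n+1}\subset W_n,$ and $W_n\neq\Omega$ because $\delta_{n-1}(J)>0.$ So Lemma \ref{le foliation} applies to the lifts of these spaces to $\C^{k+1}.$
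\end{proof}

\begin{proof}[Proof of Theorem \ref{th val}]
We first degenerate $F$ to a product. We claim that, for an iterate and in suitable coordinates, there are a partition of the variables into blocks and a matrix $\lambda_s=\mathrm{diag}(s^{\rho_i}),$ scalar on each block, such that
$$F_s:=\lambda_s^{-d}\circ F\circ\lambda_s\longrightarrow H=H_1\times\cdots\times H_l\qquad\text{as }s\to0^+,$$
where each $H_i$ is non-degenerate and has no fibered iterate. Start with one block and $H=F.$ If an iterate of some $H_i$ is fibered, pass to this iterate, split the block as $(x',x'')$ and increase the exponent of $x'$ slightly. This replaces $H_i$ by $H_i'\times H_i''(0,\cdot).$ The process stops after at most $k$ steps.

Let $\mathbb T$ be the torus of matrices which are scalar on each block. Let $\mathbb U$ be the unipotent group of matrices $u$ with $\lambda_s^{-1}u\lambda_s\to\mathrm{id}.$ Denote their Lie algebras by $\mathfrak t$ and $\mathfrak u.$ For a linear vector field $\xi,$ the formula
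$$(\mathcal T_F\xi)(P)=d^{-1}\tr\big(\xi(P\circ F)\big)$$
defines another linear vector field. The operator $\mathcal T_F$ depends continuously on $F,$ and $\mathcal T_H$ is the identity on $\mathfrak t.$ Since
$$\lambda_s^{-d}(\mathcal T_F\xi)\lambda_s^d=\mathcal T_{F_s}(\lambda_s^{-1}\xi\lambda_s),$$
$\mathcal T_F$ preserves $\mathfrak t\oplus\mathfrak u$ and is the identity modulo $\mathfrak u.$ So $\mathfrak g=\bigcap_n\mathcal T_F^n(\mathfrak t\oplus\mathfrak u)$ projects onto $\mathfrak t.$

For a regular orbit in $\mathscr V_C,$ Lemma \ref{le theta} gives
$$v_0\big((\mathcal T_F^n\xi)P\big)\geq d^{-n}v_{-n}\big(\xi(P\circ F^n)\big)\geq v_0(P)-Cd^{-n}.$$
Hence $v_0(\xi P)\geq v_0(P)$ for $\xi\in\mathfrak g.$ So the algebraic subgroup of $\mathbb T\mathbb U$ which fixes all regular orbits has a Lie algebra containing $\mathfrak g,$ and it projects onto $\mathbb T.$ By the conjugacy of maximal tori, it contains a conjugate of $\mathbb T$ by an element of $\mathbb U.$ Conjugating $F$ by this element does not change $H.$ We may thus assume that $\mathbb T$ fixes all regular orbits.

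Let $\mathbf v$ be a regular orbit. By $\mathbb T$-invariance, $v_n(P)$ is the least value of the multihomogeneous components of $P.$ If $P$ is multihomogeneous, then $P\circ H$ is one of the components of $P\circ F.$ It follows that $v_{n+1}\leq H_\bullet v_n.$ As $\theta(H_\bullet v_n)\leq\theta(v_n)=\theta(v_{n+1}),$ Lemma \ref{le theta} gives $v_{n+1}=H_\bullet v_n.$

So the restriction of $\mathbf v$ to the $i$-th block is, up to a fixed multiple of the degree, a bounded orbit of $H_i.$ By Proposition \ref{pro fibered} and Lemma \ref{le regular}, this orbit is trivial. Hence $w_j=v_n(x_j)$ does not depend on $n,$ and $v_n(\Jac H)=(d-1)\sum w_j.$ Since $\Jac H$ is a component of $J,$ we get $v_n(J)\leq(d-1)\sum w_j.$ Thus $\beta\leq0$ on all shifts of $\mathbf v,$ and $v_n=v_w$ by Lemma \ref{le beta}. We conclude by Lemma \ref{le regular}.
\end{proof}

\section{Psh functions and volume estimates}\label{sec psh}
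From now on, the iterate and the coordinates are those of Theorem \ref{th val}.

\begin{proposition}\label{pro lebesgue}
For every homogeneous $P\neq0,$ the sequence $d^{-n}\log|P\circ F^n|$ converges to $h_P(\Phi)$ in $L^1_{loc}.$ Moreover, $d^{-n}\log|J_n|$ converges to $\sum G_i.$
\end{proposition}
\begin{proof}
These sequences are relatively compact. Fix a non-principal ultrafilter on $\mathbb N.$ For $j\in\mathbb Z,$ let $u_{P,j}$ be the psh limit of $d^{-n-j}\log|P\circ F^{n+j}|$ along it. An inequality between psh functions holds everywhere if it holds almost everywhere. So for each $x\neq0,$ the formula
$$v_j(P)=\deg(P)G(x)-u_{P,j}(x)$$
defines an orbit of valuations, with values in $[0,+\infty]$ a priori. Put $A_j(x)=\sum_{i\geq1}d^{-i}v_{j-i}(J).$ The limit of $d^{-n-j}\log|J_{n+j}|$ is $(k+1)G-A_j.$ By \eqref{eq chain}, Cauchy's estimates and Hartogs' lemma,
$$u_{\partial_iP,j}+(k+1)G-A_j\leq u_{P,j}+kG.$$
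So $v_j\in\mathscr V_{A_j(x)}$ when $A_j(x)$ is finite.

The functions $A_j$ are bounded in $L^1(\PP^k).$ By Fatou's lemma, for almost every $x$ there is a constant $C$ with $A_j(x)\leq C$ for arbitrarily negative $j.$ Since $\tau$ is non-increasing, $\tau(v_j)\leq C$ for all $j,$ and then $A_j(x)\leq(k+1)C$ for all $j.$ So the orbit is bounded.

By Theorem \ref{th val}, almost everywhere the vector $b=(u_{x_i,0})_i$ belongs to $\Sigma$ and $u_{P,0}=h_P(b).$ Since $r$ is Lipschitz and homogeneous, the definition of $\Phi$ gives $\Phi=r(b)=b.$ The limit is thus independent of the ultrafilter. The last assertion follows from $J_n=\prod_{j<n}J\circ F^j$ and Lemma \ref{le cone}.
\end{proof}

This means that the image of a small ball fills a polydisc, up to a small factor at the scale $e^{-d^n}.$ We use it as follows.

\begin{proposition}\label{pro potential}
Let $U_n$ be potentials and put $h_n(a)=d^{-n}\sup\{U_n(x)\,:\,|x_i|\leq e^{d^na_i}\}.$ If $d^{-n}U_n\circ F^n$ tends to a potential $U$ in $L^1_{loc}$ along a subsequence, then $h_n(\Phi)$ tends to $U$ pointwise outside $Z_\infty$ along this subsequence.
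\end{proposition}
\begin{proof}
The functions $h_n$ are non-decreasing and commute with the addition of constants. Fix $x\notin Z_\infty$ and $\epsilon>0.$ Put $b=\Phi(x),$ and let $B$ be a closed ball centered at $x$ on which $\|\Phi-b\|\leq\epsilon$ and $U\leq U(x)+\epsilon$ (or $U\leq-1/\epsilon$ if $U(x)=-\infty$). By \eqref{eq Gi}, for large $n$ the set $F^n(B)$ lies in the polydisc $\Delta_n$ with radii $e^{d^n(b_i+2\epsilon)}.$ The submean inequality gives $U(x)\leq\liminf h_n(b)+2\epsilon.$

The volume of $F^n(B)$ is at least $d^{-(k+1)n}\int_B|J_n|^2.$ By Proposition \ref{pro lebesgue}, this is at least $e^{-c\epsilon d^n}$ times the volume of $\Delta_n,$ where $c$ depends only on $k.$ Potentials with supremum $0$ on the unit polydisc form a compact family, so they satisfy a uniform H\"ormander exponential estimate. After rescaling $\Delta_n,$ we get
$$\sup_Bd^{-n}U_n\circ F^n\geq h_n(b)-c'\epsilon,$$
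with $c'$ depending only on $k.$ By Hartogs' lemma, $\limsup h_n(b)\leq\sup_BU+c'\epsilon.$ We conclude by letting $\epsilon\to0.$
\end{proof}

The first assertions of Theorem \ref{th limit} follow from Section \ref{sec green} and Proposition \ref{pro lebesgue}. Assertion (1) follows from Proposition \ref{pro potential} for a constant sequence $U_n,$ since the sequence $d^{-n}U_n\circ F^n$ is then relatively compact.

Let $\mathscr C_q$ be the set of positive closed currents $S$ of dimension $q$ such that:
\begin{itemize}
\item for every $n,$ we have $S=L^nS_n$ for some positive closed current $S_n;$
\item every quasi-psh function is integrable with respect to $S\wedge\omega^q.$
\end{itemize}
The integrals of $\omega$-psh functions with maximum $0$ are then uniformly bounded, and $S$ has no mass on proper analytic subsets.

We use the following result of \cite{gz,bbgz}. A probability measure $\sigma$ which integrates all quasi-psh functions is the non-pluripolar product $(dd^cU)^k$ of a potential $U,$ unique up to a constant. These potentials are exactly the maximizers of $\mathrm E(U)-\int(U-G)d\sigma,$ where $\mathrm E$ is the Monge-Amp\`ere energy.

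\begin{proposition}\label{pro measure}
If $\sigma\in\mathscr C_0,$ then $d^{-n}\log|P\circ F^n|-h_P(\Phi)$ tends to $0$ in $L^1(\sigma)$ for every homogeneous $P\neq0.$
\end{proposition}
\begin{proof}
Consider first the measures $\mu_b=(dd^cG^{(b)})^k$ with $b\in\Sigma.$ They satisfy $\mu_b=L^n\mu_{d^nb}.$ By \eqref{eq Gb}, the change of variables $x\mapsto e^bx$ and the CLN inequality, the function
$$\log|P|-\deg(P)G^{(b)}-h_P(b)$$
is bounded in $L^1(\mu_b),$ uniformly in $b.$ We apply this to $d^nb$ and pull back by $f^n.$ This gives, uniformly in $b,$
$$\big\|d^{-n}\log|P\circ F^n|-\deg(P)G^{(b)}-h_P(b)\big\|_{L^1(\mu_b)}=O(d^{-n}).$$
For $P=x_i,$ \eqref{eq Gi} yields $G_i\geq b_i+G^{(b)}$ $\mu_b$-almost everywhere. The reverse inequality holds by definition. So $\Phi=b+G^{(b)}$ $\mu_b$-almost everywhere, and the proposition holds for $\mu_b,$ uniformly in $b.$

Now let $\sigma\in\mathscr C_0$ have mass $1.$ Let $\nu$ be its image under $\Phi-G$ and put $\sigma'=\int\mu_b\,d\nu(b).$ It suffices to prove that $\sigma=\sigma'.$ The measure $\nu$ has a finite first moment, so $\sigma'\in\mathscr C_0$ by the CLN inequality. The image of $\sigma'$ under $\Phi-G$ is also $\nu.$

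Let $U,$ $U'$ and $U_n$ be the potentials of $\sigma,$ $\sigma'$ and $(f^n)_*\sigma.$ Since $\sigma=L^n((f^n)_*\sigma),$ uniqueness allows us to normalize $U_n$ so that $U=d^{-n}U_n\circ F^n.$ By Proposition \ref{pro potential}, $U-G$ is a function of $\Phi-G$ outside $Z_\infty.$ The same holds for $U'.$ Hence $U-U'$ has the same integral for $\sigma$ and $\sigma'.$ As $U'$ is a maximizer for $\sigma',$
$$\mathrm E(U')-\mathrm E(U)\geq\int(U'-U)d\sigma'=\int(U'-U)d\sigma.$$
So $U'$ is also a maximizer for $\sigma,$ and $\sigma=\sigma'.$
\end{proof}

\section{Exceptional sets}\label{sec exc}
We recall some facts from \cite[Section 1.4]{ds-lec}. An analytic set $Z$ with $f^{-1}(Z)\subset Z$ is totally invariant, and each of its components is totally invariant under an iterate. The set $\Exc$ is the same for all iterates. For $a\notin\Exc,$ we have $L^n\delta_a\to T^k.$ Repelling periodic points are Zariski dense.

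The next statement is only needed for currents with mass on $\Exc.$ It is known as the linearity conjecture, see \cite{ds-equi,horing}. Totally invariant sets are the subject of the recent preprints \cite{bh,lm,my}, and we claim no priority for this statement. We include a proof so as not to depend on them. It splits pull-backs of differential forms by the trace, as in \cite{kt}.

\begin{proposition}\label{pro linear}
An irreducible analytic set $E$ which is totally invariant under an iterate of $f$ is a linear subspace.
\end{proposition}
\begin{proof}
We argue by induction on $e=\dim E$ and pass freely to iterates. The case $e=0$ is trivial. Let $X\subset\C^{k+1}$ be the cone over $E.$ Let $\mathcal W$ be the finitely generated module of rational $(e+1)$-forms on $X$ which are regular on a resolution. Let $\mathcal N\subset\mathcal W$ consist of the restrictions of polynomial forms. Both modules are stable under $F^*,$ and $\mathcal W$ is stable under $(F|_X)_*.$ So is $\mathcal N.$ Indeed, for a polynomial form $\eta,$ the form $F_*\eta$ is polynomial, and the continuity of $F^*$ gives
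$$F_*\eta\wedge[X]=F_*(\eta\wedge F^*[X])=d^{k-e}F_*(\eta\wedge[X]).$$

We show that the support $Z$ of $\mathcal W/\mathcal N$ is empty. Let $x\in X,$ $y=F^n(x),$ and let $\mm_y$ be the maximal ideal of $y.$ We first observe that
\begin{equation}\label{eq split}
(F^n)^*\mathcal W\subset\mathcal N_x+(F^n)^*(\mm_y)\,\mathcal W_x\quad\Longrightarrow\quad y\notin Z.
\end{equation}
Indeed, for $\eta\in\mathcal W,$ choose a regular function $g$ with $g(x)\neq0,$ vanishing at the other preimages of $y,$ such that $g\,(F^n)^*\eta\in\mathcal N+(F^n)^*(\mm_y)\mathcal W.$ Taking traces gives $((F^n)_*g)\,\eta\in\mathcal N+\mm_y\mathcal W,$ and $(F^n)_*g$ does not vanish at $y.$ We conclude by Nakayama's lemma.

In particular $F^{-1}(Z)\subset Z.$ Suppose that $Z\neq\varnothing.$ It is a cone, and its components are linear by induction. For an iterate, there is a fixed point $z$ at which $Z$ is smooth and $F|_Z$ is a local isomorphism; we take $z=0$ if $Z=\{0\}.$ Put $\mm=\mm_z.$ At $z,$ the ideal $\mm$ is generated by $(F^n)^*\mm$ and the ideal $I_Z$ of $Z.$ Fix $a$ with $I_Z^a\mathcal W\subset\mathcal N.$ By \eqref{eq split}, we get a contradiction if $(F^n)^*\mathcal W\subset\mm^a\mathcal W_z$ for some $n.$

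The local degree of $F$ at $z$ is at least $d^{k+1-\dim_zZ},$ which exceeds its generic local degree $d^{k-e}$ along $X.$ The map $F$ permutes the branches of $X$ at $z,$ and we may assume that it fixes them. It is then not injective on any branch $Y.$ So it is not invertible on the Zariski cotangent space of $Y.$ Consider the nilpotent part of $F^*$ on $\mathcal O_{Y,z}/\mm^j.$ For each $j$ it provides $g_j\in\mm\setminus\mm^2$ such that $g_j\circ F^n\in\mm^j$ on $Y$ for all large $n.$

Take a resolution of $X$ on which $\mm$ defines a normal crossing divisor $D.$ By Izumi's theorem \cite{izumi}, the orders of $g_j$ along the components of $D$ above $Y$ are bounded. The rest of the divisor of $g_j$ then has bounded degree on these components, hence bounded multiplicities. So there is $\epsilon>0,$ independent of $j,$ such that $|g_j|^{-2\epsilon}|\eta|^2$ is integrable on $Y$ near $z$ for all $\eta\in\mathcal W.$ Pulling back, $\|x-z\|^{-2\epsilon j}|(F^n)^*\eta|^2$ is integrable near $z$ on every branch, for large $n.$ So $(F^n)^*\eta$ vanishes along $\lfloor\epsilon j\rfloor D.$ The modules of forms vanishing along the multiples of $D$ make up a finitely generated module over the Rees algebra of $\mm.$ Hence $(F^n)^*\eta\in\mm^a\mathcal W_z$ if $j$ is large. This contradiction shows that $\mathcal W=\mathcal N.$

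Let $\widetilde E$ be a resolution of $E$ and $H$ the pull-back of the hyperplane class. The part of weight $e$ of $\mathcal W$ is $H^0(\widetilde E,K_{\widetilde E}+eH).$ It vanishes, since $\mathcal N$ only has weights at least $e+1.$ By adjunction and Kawamata-Viehweg vanishing, it surjects onto $H^0(\Gamma,K_\Gamma+H)$ for a general curve section $\Gamma.$ This space has dimension $\mathrm{genus}(\Gamma)-1+\deg E.$ So $\deg E=1.$
\end{proof}

Let $\iota:E\to\PP^k$ be the inclusion of a totally invariant linear subspace. By the Skoda-El Mir theorem and the support theorem, the part of a positive closed current carried by $E$ is $\iota_*S'$ for a positive closed current $S'$ on $E.$ If $L_E$ is the operator associated with $f|_E,$ then
\begin{equation}\label{eq restriction}
L(\iota_*S')=\iota_*(L_ES').
\end{equation}
By continuity, it is enough to check this for smooth $S'.$ In that case $\iota_*S'=[E]\wedge\varpi^*S'$ for a linear projection $\varpi$ onto $E,$ and we use $L[E]=[E].$

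\section{Kernels and tropicalization}\label{sec ker}
Let $A=(A_0,\ldots,A_k)$ be potentials on $\C^{2k+2}$ which are finite and continuous outside the origin. For a positive closed current $S$ on $\PP^k,$ define
$$\K_AS=(\pi_1)_*\big(\pi_2^*S\wedge dd^cA_0\wedge\cdots\wedge dd^cA_k\big).$$
This positive closed current depends continuously on $S.$ It has the same bidegree and mass as $S,$ because the kernel is cohomologous to $[x=y].$ An integration by parts gives, for a test form $\phi,$
\begin{equation}\label{eq lip}
|\langle\K_AS-\K_BS,\phi\rangle|\leq c\,\|A-B\|_\infty\|\phi\|_{\mathscr C^2}\|S\|.
\end{equation}
Let $F'$ be a non-degenerate homogeneous map of degree $d,$ with associated operator $L'.$ Then
\begin{equation}\label{eq equiv}
L(\K_AS)=\K_{A'}(L'S),\qquad\text{where }A'(x,y)=d^{-1}A(F(x),F'(y)).
\end{equation}
For smooth $A$ and $S,$ this is the change of variables $y\mapsto F'(y),$ of degree $d^{k+1},$ in the fibers of $\pi_1.$ The general case follows by approximation.

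We write $\K_M$ and $\K_M'$ for the operators given respectively by
$$A_i^M=\max\big(G_i^M(x),G_i^M(y)\big)\qquad\text{and}\qquad\max\big(G_i^M(x),\Psi_i^M(y)\big).$$
These kernels are modeled on the equations of the tropical diagonal \cite{ar}.

We now prove that $\Trop(S)$ exists. The class of torus-invariant currents is larger than that of the symmetric super-currents of \cite{lagerberg}, which explains the last step of the proof.

\begin{proposition}\label{pro trop}
If a positive closed current $S$ is invariant under the diagonal unitary matrices, then $L_0^nS$ converges.
\end{proposition}
\begin{proof}
By \eqref{eq restriction} and induction on $k,$ we may assume that $S$ has no mass on the coordinate hyperplanes. Let $q$ be its dimension and $T_0$ the Green current of the power map. Then $L_0^n(S\wedge T_0^q)$ tends to $\|S\|T_0^k.$ This settles the case $q=0,$ and shows that no limit value $S_\infty$ of $L_0^nS$ charges the hyperplanes. Assume $q\geq1$ and use the coordinates $z_j=e^{a_j+i\vartheta_j}$ on $(\C^*)^k.$

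For a function $\psi$ of $a\in\R^k,$ put $\psi^t(a)=t\psi(a/t).$ If $\psi$ is convex, this is a psh function of $(z,\zeta),$ where $t=\mathrm{Re}\,\zeta>0.$ For smooth compactly supported $\psi_0,\ldots,\psi_q,$ let
$$m_S(t)=\int\psi_0^t\,dd^c\psi_1^t\wedge\cdots\wedge dd^c\psi_q^t\wedge S.$$
Then $dd^c_\zeta m_S$ is the push-forward of $\bigwedge_{j=0}^qdd^c_{z,\zeta}\psi_j^t\wedge S.$ Let $\ell(a)=\log(1+\sum e^{a_j}).$ In the same way, the push-forward of $(dd^c_{z,\zeta}\ell^t)^{q+1}\wedge S$ is the $dd^c_\zeta$ of
$$\mathrm e(t)=\sum_{j=0}^q\int_{\PP^k}(\ell^t-\ell)\,(dd^c\ell^t)^j\wedge(dd^c\ell)^{q-j}\wedge S.$$
This function is convex and is $O(t),$ so $\mathrm e''$ has finite mass on $[1,\infty).$ Since $C\ell\pm\psi_j$ is convex for large $C,$ the function $|m_S''|$ is dominated by a multiple of $\mathrm e''.$ Hence $m_S(t)/t$ has a limit $m.$ As $m_{L_0^nS}(t)=d^{-n}m_S(d^nt),$ every limit value satisfies
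\begin{equation}\label{eq moments}
m_{S_\infty}(t)=mt\qquad\text{for all }t>0.
\end{equation}

It remains to see that these numbers determine $S_\infty.$ Let $|a|$ be the Euclidean norm. By \eqref{eq moments}, the mass of $S_\infty\wedge(dd^c|a|^2)^q$ on $\{|a|<t\}$ is proportional to $t^q,$ so $S_\infty$ has no mass on $\{a=0\}.$ On $\{a\neq0\},$ the measure $S_\infty\wedge(dd^c|a|)^q$ is invariant under the dilations of $a,$ again by \eqref{eq moments}. It has finite mass, because $|a|+\sum a_j$ is psh with logarithmic growth on $\C^k.$ So it vanishes.

The kernel of $dd^c|a|$ is the complex line spanned by $\xi=\sum a_j\partial/\partial a_j.$ By positivity, the contraction of $S_\infty$ with $\xi$ is zero. By Cartan's formula, $S_\infty$ is invariant under the flow of $\xi.$ So the coefficients of its component with $j$ factors $da$ are homogeneous distributions of degree $-j.$ Let $N$ and $N'$ be the derivations of the exterior algebra given by $da_l\mapsto d\vartheta_l\mapsto0$ and $d\vartheta_l\mapsto da_l\mapsto0.$ They generate an action of $\mathfrak{sl}_2.$ Having bidegree $(p,p),$ the current $S_\infty$ is killed by $N-N'.$ By homogeneity, so is each of its components. Hence $S_\infty$ is killed by both $N$ and $N'.$

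It is therefore determined by its pairing with the $\mathfrak{sl}_2$-invariant forms whose coefficients depend only on $a.$ By the first fundamental theorem of invariant theory, the invariant forms are generated by the forms $da_j\wedge d\vartheta_l+da_l\wedge d\vartheta_j,$ which are multiples of $dd^c(a_ja_l).$ So these pairings are given by \eqref{eq moments}.
\end{proof}

\section{Convergence of pull-backs}\label{sec conv}
The main step is the following reproducing formula.

\begin{theorem}\label{th repro}
Let $S\in\mathscr C_q$ with $0\leq q\leq k-1.$ Then:
\begin{itemize}
\item[$(a_q)$] for every homogeneous $P\neq0,$ the function $d^{-n}\log|P\circ F^n|-h_P(\Phi)$ tends to $0$ in measure with respect to $S\wedge\omega^q;$
\item[$(b_q)$] $\K_MS$ tends to $S$ as $M\to\infty.$
\end{itemize}
\end{theorem}

Assertion $(a_0)$ follows from Proposition \ref{pro measure}. So the theorem is a consequence of the next two lemmas. In the first one, we move $S$ by small automorphisms, as in \cite{ds-super}, but we only use diagonal ones.

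\begin{lemma}
Assertion $(a_q)$ implies $(b_q).$
\end{lemma}
\begin{proof}
We show that $S\leq\K_MS$ on the open set $O_M=\{\min_iG_i>G-M\}.$ This is enough, because the two currents have the same mass and the sets $O_M$ increase to the complement of $Z_\infty.$

The functions $d^{-j}\log|J\circ F^j|-\deg(J)G$ are bounded in $L^1(S\wedge\omega^q).$ So $(a_q)$ and Lemma \ref{le cone} imply that $d^{-n}\log|J_n|$ tends to $\sum G_i$ in measure, on any local lift to $\C^{k+1}.$

Let $\phi$ be a positive test form supported in $O_M,$ and let $\epsilon>0.$ Below, the constants $c_i$ depend only on $k,$ and $n$ is large. By a partition of unity, $\phi$ is a finite sum of positive forms $\phi',$ each supported in a ball having a lift near which $\|\Phi-b\|<\epsilon$ for some $b\in\R^{k+1}.$ Fix such a form. Put $\widetilde F=e^{-d^nb}F^n$ and let $\widetilde f$ be the induced endomorphism of $\PP^k.$ By \eqref{eq Gi} and Cauchy's estimates, the $\mathscr C^2$-norm of $\widetilde F$ near the lift is at most $e^{2\epsilon d^n}.$ Take a smooth function $0\leq\chi\leq1$ equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty),$ and put
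$$\chi_n=\chi\big(e^{(2k+3)\epsilon d^n}|\widetilde F_0\cdots\widetilde F_k\,\Jac\widetilde F|\big).$$
Then $\chi_n\to1$ in measure. On the support of $\chi_n\phi',$ all the $|\widetilde F_i|$ and $|\Jac\widetilde F|$ are at least $e^{-c_1\epsilon d^n}.$ So $\widetilde f$ is a local biholomorphism there, and $\widetilde f_*(\chi_n\phi')$ is smooth with $\mathscr C^1$-norm at most $e^{c_2\epsilon d^n}.$

Write $S=L^nS_n$ and put $\rho=e^{-(c_2+1)\epsilon d^n}.$ Let $S_n'$ be the average of the images of $S_n$ under the matrices $\mathrm{diag}(1+\gamma_i)$ with $|\gamma_i|=\rho.$ These matrices commute with $e^{-d^nb},$ and the image of $S_n$ under $e^{-d^nb}$ has mass $\|S\|.$ Hence the $\mathscr C^1$ estimate gives
\begin{equation}\label{eq move}
\langle S,\phi'\rangle=\langle L^nS_n,\chi_n\phi'\rangle+o(1)=\langle L^nS_n',\chi_n\phi'\rangle+o(1).
\end{equation}

Consider the potentials
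$$B_i(x,y)=\max\big(\log|x_i-y_i|,\ \log(\rho|y_i|),\ A_i^{Md^n}(x,y)-c_3\epsilon d^n\big),$$
where $c_3=c_1+c_2+3.$ Let $[x]$ be close to the image under $f^n$ of the support of $\chi_n\phi'.$ Then $\log|x_i|\geq G_i(x)-(c_1+1)\epsilon d^n$ and $G_i(x)>G(x)-Md^n.$ If moreover $|x_i-y_i|<2\rho|y_i|$ for all $i,$ then \eqref{eq Gi} gives $A_i^{Md^n}(x,y)=G_i(x)+O(1).$ So the third term in $B_i$ is smaller than the second one. On this open set, $\bigwedge dd^cB_i$ is therefore the average of the graphs $\{x_i=(1+\gamma_i)y_i\}.$ It follows that $S_n'\leq\K_BS_n$ near the image of the support. By \eqref{eq move},
$$\langle S,\phi'\rangle\leq\langle L^n\K_BS_n,\phi'\rangle+o(1).$$
The potentials $B$ do not depend on $\phi',$ so the same inequality holds for $\phi.$ By \eqref{eq equiv}, $L^n\K_BS_n=\K_{B'}S$ with $B'=d^{-n}B(F^n(x),F^n(y)).$ Since $\log|x_i|$ and $\log|y_i|$ are at most $A_i^{Md^n}+O(1),$ we have $\|B'-A^M\|_\infty\leq c_3\epsilon.$ We apply \eqref{eq lip} and let $n\to\infty,$ then $\epsilon\to0.$ This gives $\langle S,\phi\rangle\leq\langle\K_MS,\phi\rangle.$
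\end{proof}

\begin{lemma}
For $q\geq1,$ assertion $(b_{q-1})$ implies $(a_q).$
\end{lemma}
\begin{proof}
Let $e=\deg P\geq1$ and fix $M'>0.$ Consider the continuous potentials
$$u_n=\max\big(e^{-1}d^{-n}\log|P\circ F^n|,\,G-M'\big),\qquad u=\max\big(e^{-1}h_P(\Phi),\,G-M'\big).$$
By \eqref{eq Gi}, $u_n\leq u+O(d^{-n}).$ Since $M'$ is arbitrary and $S$ has no mass on $Z_\infty,$ it suffices to prove that $\int(u_n-u)S\wedge\omega^q\to0.$ By Proposition \ref{pro measure}, $u_n-u$ tends to $0$ in $L^1(\sigma)$ for every $\sigma\in\mathscr C_0.$

Put $Q_n=dd^cu_n\wedge S$ and $Q=dd^cu\wedge S.$ We claim that $Q_n\to Q.$ Both $Q_n$ and $Q$ are images under $L^n$ of positive closed currents, and the $u_n-G$ are uniformly bounded. By compactness and the CLN inequality, $Q$ and all limit values of $Q_n$ belong to $\mathscr C_{q-1}.$ In view of $(b_{q-1}),$ it is enough to check that $\K_MQ_n-\K_MQ\to0$ for each $M.$ For a test form $\phi,$ an integration by parts gives
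$$|\langle\K_MQ_n-\K_MQ,\phi\rangle|\leq c\,\|\phi\|_{\mathscr C^2}\int|u_n-u|\,d\sigma_M,$$
where
$$\sigma_M=(\pi_2)_*\Big(\pi_1^*\omega^q\wedge\pi_2^*S\wedge\bigwedge_idd^cA_i^M\Big).$$

Let us verify that $\sigma_M\in\mathscr C_0.$ If the $dd^cA_i^M$ are replaced by the Fubini-Study form of $\PP^{2k+1},$ this measure becomes $S\wedge\omega^q.$ So $\sigma_M$ integrates quasi-psh functions, by the CLN inequality on the blow-up. Away from the critical fibers, a local deck transformation of $f^n$ preserves $S.$ It has a homogeneous lift $\kappa$ with $F^n\circ\kappa=F^n,$ and then $G_i\circ\kappa=G_i.$ So the map $(x,y)\mapsto(x,\kappa(y))$ preserves every factor in the definition of $\sigma_M.$ Hence $\sigma_M$ is invariant under local deck transformations. As it has no mass on proper analytic sets, $\sigma_M=L^n((f^n)_*\sigma_M).$ This proves the claim.

Finally, write $\omega=T+dd^cg$ with $g$ continuous. Then
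$$\int(u_n-u)S\wedge\omega^q=\int(u_n-u)S\wedge T^q+\sum_{j=0}^{q-1}\int g\,(Q_n-Q)\wedge\omega^j\wedge T^{q-1-j}.$$
The first term on the right tends to $0$ because $S\wedge T^q\in\mathscr C_0.$ The other terms tend to $0$ by the claim, since $T$ has continuous potentials.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th limit}]
Let $S$ have dimension $q$ and no mass on $\Exc,$ and let $S_\infty$ be a limit value of $L^nS.$ The measure $S\wedge T^q$ has no mass on $\Exc,$ so
$$S_\infty\wedge T^q=\lim L^n(S\wedge T^q)=\|S\|T^k.$$
By compactness and the CLN inequality, $S_\infty\in\mathscr C_q.$

We apply \eqref{eq equiv} to $f^n$ twice, first with the power map and then with $F^n$ in the second variable. This gives
$$\K_M'(L_0^nS)=L^n(\K'_{Md^n}S)=\K_B(L^nS),$$
where $B_i=\max\big(G_i^M(x),d^{-n}\Psi_i^{Md^n}(F^n(y))\big).$ By \eqref{eq Gi}, $B-A^M=O(d^{-n}).$ The kernel of $\K_M'$ is invariant under the diagonal unitary matrices acting on $y,$ so $\K_M'(L_0^nS)=\K_M'(L_0^n\overline S).$ By \eqref{eq lip} and Proposition \ref{pro trop}, we obtain
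$$\K_MS_\infty=\K_M'\Trop(S).$$
Theorem \ref{th repro} now gives $S_\infty=\lim_M\K_M'\Trop(S).$ So there is only one limit value, and (2) is proved.

If $\Sigma$ contains a non-constant vector $b,$ let $x'$ be the variables for which $b_i$ is minimal. The corresponding $F_i$ depend only on $x',$ so $F$ is fibered. Under the hypothesis of (3), we therefore have $G_i=G$ for all $i.$ Let each $A_i$ be the Fubini-Study potential of $\PP^{2k+1}.$ Then $\K_AS=\|S\|\omega^p$ by unitary invariance. By \eqref{eq equiv} and \eqref{eq lip},
$$\K_MS_\infty=\lim L^n(\K_AS)=\|S\|T^p.$$
Hence $S_\infty=\|S\|T^p.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th main}]
We use induction on $k.$ Pass to an iterate as in Theorem \ref{th limit}, and then to a further iterate under which each component $E_j$ of $\Exc$ is totally invariant. These components are linear by Proposition \ref{pro linear}. Write $S=S'+\sum S_j,$ where $S'$ has no mass on $\Exc$ and $S_j$ is a positive closed current on $E_j.$ The pull-backs of $S'$ converge by Theorem \ref{th limit}. By \eqref{eq restriction}, those of $S_j$ are its pull-backs under $f|_{E_j}.$ They are constant if $S_j$ is a multiple of $[E_j].$ Otherwise, by induction, they converge along the multiples of an integer which depends only on $f|_{E_j}.$ A common multiple of these integers gives $N.$
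\end{proof}

\end{document}
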